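\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\bM}{\mathbf M}

\title[Complements of every large index]{Complements of every large index and effective klt complements on Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Delta$ be a log canonical Calabi--Yau boundary with arbitrary real coefficients on a Fano type fibration of dimension $d$. We prove that for every $N$ divisible by $N_0(d)$ there is an $N$-complement whose coefficients are at least those of $\Delta$ minus $C(d)/N$. The rate $1/N$ is optimal. We use this to make Shokurov's conjecture on klt complements effective over curves and surfaces. In particular, an $\epsilon$-lc Fano fibration of relative dimension $r$ over a curve has, near any fiber, a klt $N$-complement containing $1/N$ times that fiber, with $N=O(\epsilon^{-2^r})$. This order is optimal.
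\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\CC$. Let $f:X\to Z$ be a Fano contraction of relative dimension $r$ with $X$ $\epsilon$-lc. Confirming a conjecture of M\textsuperscript{c}Kernan and Shokurov, Birkar \cite{Bi23a} bounded the singularities of $Z$ and the multiplicities of the fibers in terms of $r$ and $\epsilon$. For toric $f$, B.~Chen \cite{Ch23} found how these bounds depend on $\epsilon$: the multiplicities are $O(\epsilon^{-2^r})$. Polynomial estimates of this kind without a torus action were obtained recently by Jiao \cite{Ji26} and by Bie, Du and Yu \cite{BDY26}.

These are numerical statements. Shokurov also predicted a geometric one, which asks for anti-pluricanonical sections. An \emph{$N$-complement over} a closed point $z\in Z$ is an effective $\Q$-divisor $\Theta$ such that $(X,\Theta)$ is lc and $N(K_X+\Theta)\sim0$ over a neighborhood of $z$. We call it klt if $(X,\Theta)$ is klt there.

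\begin{conj}[Shokurov]\label{conj}
Given $d,p\in\Z_{>0}$ and $\epsilon>0$, there is $N$ with the following property. If $(X,B)$ is an $\epsilon$-lc pair of dimension $d$ with $pB$ integral, $X$ is of Fano type over $Z$, and $-(K_X+B)$ is nef over $Z$, then there is a klt $N$-complement $\Theta\geq B$ over each closed point of $Z$.
\end{conj}

Birkar \cite[Corollary 1.4]{Bi23a} proved this for Fano fibrations over curves, and B.~Chen \cite{Ch24} proved it for $\dim Z\leq2$. The preprints \cite{OA26a,OA26b} treat the general case. These proofs give no rate of growth of $N$ as $\epsilon\to0$. Even a polynomial bound for the lc threshold $\delta$ of a fiber does not give one. One has to find a complement of a boundary with the small coefficient $\delta$, and the complement theorems of \cite{Bi19,HLS19,Sh20} do not say how the index depends on the coefficients. Our first result gives such a rate over curves.

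\begin{thm}\label{thm1}
Given $r,p\in\Z_{>0}$, there are $N_0,C\in\Z_{>0}$ with the following property. Let $0<\epsilon\leq1$ and assume that
\begin{itemize}
\item $f:X\to Z$ is a contraction of relative dimension $r$ onto a smooth curve,
\item $(X,B)$ is $\epsilon$-lc and $pB$ is integral, and
\item $-(K_X+B)$ is nef and big over $Z$.
\end{itemize}
Then for every closed point $z\in Z$ and every $N\geq C\epsilon^{-2^r}$ divisible by $N_0$, there is a klt $N$-complement $\Theta\geq B+\frac1Nf^*z$ over $z$.
\end{thm}

\begin{rem}
The inequality $\Theta\geq\frac1Nf^*z$ forces $N$ to exceed all multiplicities of $f^*z$. By \cite[Example 1.4]{Ch23} these can have order $\epsilon^{-2^r}$. So the exponent in Theorem \ref{thm1} is optimal for every $r$.
\end{rem}

Over a base of any dimension, the index is linear in the inverse of one threshold. If $E$ is a prime divisor over $X$ which does not dominate $Z$, let $\mathfrak m_E$ be the maximal ideal of the local ring of $Z$ at the generic point of the image of $E$. Put
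$$\tau=\inf_E\frac{a(E,X,B)}{\ord_E(\mathfrak m_E)}.$$

\begin{thm}\label{thm2}
Given $d,p\in\Z_{>0}$, there are $N_0,C\in\Z_{>0}$ with the following property. Let $f:X\to Z$ be a contraction of relative dimension $r\geq0$ with $\dim X=d$. Assume that $(X,B)$ is $\epsilon$-lc with $0<\epsilon\leq1$, that $pB$ is integral, and that $-(K_X+B)$ is nef and big over $Z$. Let $N$ be divisible by $N_0$. Then there is a klt $N$-complement $\Theta\geq B$ over each closed point of $Z$ in either of the following cases:

(1) $N\geq C\max\{\epsilon^{-2^r},\tau^{-1}\}$;

(2) $\dim Z=2$ and $N\geq C\epsilon^{-2^{r+1}}$.
\end{thm}

Both theorems rest on the following result, which is the main theorem of the paper. It allows arbitrary real coefficients and assumes no lower bound on log discrepancies beyond log canonicity.

\begin{thm}\label{main}
Given $d,p\in\Z_{>0}$, there are $N_0,C\in\Z_{>0}$ with the following property. Assume that
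\begin{itemize}
\item $X\to Z$ is a contraction, $\dim X=d$, and $X$ is of Fano type over $Z$, and
\item $(X,\Delta)$ is an lc pair with real coefficients and $K_X+\Delta\sim_\R0/Z$.
\end{itemize}
Then for every closed point $z\in Z$ and every positive $N$ divisible by $N_0$, there is an $N$-complement $\Theta$ over $z$ such that
$$\mult_D\Theta\geq\max\Big\{\mult_D\Delta-\frac CN,\ \frac{\lfloor p\mult_D\Delta\rfloor}{p}\Big\}$$
for every prime divisor $D$ on $X$.
\end{thm}

Here $Z$ may be a point, and $X\to Z$ may be the identity. We will use the theorem in the following form. If $pB$ and $G$ are effective integral divisors and $\Delta\geq B+tG$ with $t\geq0$, then
\begin{equation}\label{use}
\Theta\geq B+\Big(t-\frac CN\Big)G.
\end{equation}

\begin{exa}
On $\mathbb P^1$, let $\Delta$ consist of $2N+1$ points with coefficient $2/(2N+1)$. An $N$-complement has at most $2N$ components, so it misses one of these points. Hence the error $C/N$ has optimal order.
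\end{exa}

\begin{rem}
(1) When $p\Delta$ is integral, Theorem \ref{main} is a case of Birkar's theorem \cite{Bi19}. For arbitrary coefficients the closest earlier work is \cite{Sh20}. There the index is chosen, depending on the pair, from a finite set, and there is no estimate for this set in terms of the required precision. In Theorem \ref{main} every multiple of $N_0$ works, and precision $\eta$ costs an index $O(1/\eta)$.

(2) The constants $N_0$ and $C$ come from boundedness and ACC theorems and are not explicit. We do not obtain an effective lower bound for $\tau$ when $\dim Z\geq3$. We also do not prove that the complements in Theorems \ref{thm1} and \ref{thm2} can be chosen $\epsilon$-lc.
\end{rem}

\subsection*{Idea of the proof of Theorem \ref{main}}
We follow the induction of Prokhorov--Shokurov \cite{PS09} and Birkar \cite{Bi19}: a complement is lifted from a divisor, pulled back from the base of a fibration, or constructed directly in the exceptional case. Two ingredients are new.

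The first is an inductive hypothesis which ignores the denominators of most coefficients. We carry an orbifold structure along. Measured on the orbifold, each coefficient either has bounded denominator or can be increased by $s$ inside a Calabi--Yau boundary. Both kinds of adjunction preserve this condition, and each step of the induction divides $s$ by at most a constant.

The second concerns the exceptional case, where the varieties are unbounded as $s\to0$. We show that all coefficients close to $1$ can be increased by a fixed multiple of $s$. An obstruction would give two successive Mori fiber spaces. The fiber of the second is bounded independently of $s$, and the components with uncontrolled coefficients have degree less than one on it. So they miss the fiber, and what remains contradicts the global ACC.

\section{Preliminaries}

Our terminology is that of \cite{KM98,BCHM10}. The base $Z$ is taken to be affine, and is shrunk around $z$ when needed. Except in Theorem \ref{main}, divisors have rational coefficients. We write $D\sim D'$ if $D-D'$ is a principal divisor. Put
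$$\Phi_p=\{1-u/m\mid m\in\Z_{>0},\ u\in\tfrac1p\Z\cap[0,1]\}.$$
This is a DCC set whose only accumulation point is $1$.

\subsection{Generalized pairs}
We use generalized pairs (g-pairs) $(X,B,\bM)$ as in \cite{BZ16}, and abbreviate generalized lc and klt to glc and gklt. We say that $\bM$ has \emph{index} $p$ if it descends to a resolution $W$ on which $p\bM_W$ is Cartier. In that case an $N$-complement is an effective $\Theta$ such that $(X,\Theta,\bM)$ is glc and $N(K_X+\Theta+\bM_X)\sim0$. A g-pair with $K_X+B+\bM_X\sim_\Q0/Z$ is called \emph{Calabi--Yau}. It is crepant to its pushforward under any birational contraction over $Z$.

\begin{lem}\label{absorb}
Let $(X,\Psi,\bM)$ be gklt with $A=-(K_X+\Psi+\bM_X)$ ample over $Z$, and let $\eta>0$. Then there is $\Psi'\geq\Psi$ such that $K_X+\Psi'\sim_\Q0/Z$, the divisor $\Psi'-\Psi$ is big over $Z$, and for every divisor $E$ over $X$,
$$(1-\eta)\,a(E,X,\Psi,\bM)\leq a(E,X,\Psi')\leq a(E,X,\Psi,\bM).$$
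\end{lem}
\begin{proof}
Let $\pi:W\to X$ be a log resolution to which $\bM$ descends. There is a fixed $R\geq0$ such that $\bM_W+\frac12\pi^*A-\frac1kR$ is ample over $Z$ for $k\gg0$. To the crepant boundary on $W$ add $\frac1kR$, a general member of this ample class, and a general member of $\frac12\pi^*A$, both with very small coefficients. Then push down to $X$.
\end{proof}

\subsection{Fano type pairs}
Let $O\geq0$. We say that $(X,O)$ is \emph{of Fano type} over $Z$ if there is $\Delta\geq O$ with $(X,\Delta)$ klt and $-(K_X+\Delta)$ ample over $Z$. Equivalently, there is a klt Calabi--Yau boundary $\Delta^+\geq O$ with $\Delta^+-O$ big over $Z$. So the property is preserved by birational contractions. If $X$ is also $\Q$-factorial, it is a Mori dream space over $Z$ by \cite{BCHM10}.

\begin{lem}\label{extract}
Let $(X,O)$ be of Fano type over $Z$, and let $(X,\Omega,\bM)$ be glc Calabi--Yau with $\Omega\geq O$. Take a finite, possibly empty, set of exceptional divisors $E$ with $a(E,X,\Omega,\bM)<1$. Then there is a $\Q$-factorial $Y\to X$ extracting exactly these divisors, and $Y$ with the strict transform of $O$ is of Fano type over $Z$.
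\end{lem}
\begin{proof}
Apply Lemma \ref{absorb} to $(X,(1-t)\Omega+t\Delta,(1-t)\bM)$ for small $t>0$, and then \cite[Corollary 1.4.3]{BCHM10}.
\end{proof}

\subsection{Adjunction for fibrations}
Let $f:X\to T$ be a contraction, and let $(X,B,\bM)$ be glc with $K_X+B+\bM_X\sim_\Q0/T$. The canonical bundle formula (\cite{A04,FM20}) gives a g-pair $(T,B_T,\bM^T)$ with
\begin{equation}\label{disc}
a(P,T,B_T,\bM^T)=\min_E\frac{a(E,X,B,\bM)}{e_E}.
\end{equation}
Here $E$ runs over the prime divisors over $X$ such that $\ord_E$ restricts to $e_E\ord_P$ on $\CC(T)$ with $e_E>0$.

\begin{thm}[{\cite[Theorem 1.5 and its proof]{FM20}; \cite[Proposition 6.3]{Bi19} for $\bM=0$}]\label{cbf}
Assume in addition that $X$ is projective of dimension $\leq d$ and of Fano type, that $\bM$ has index $p$, and that the horizontal coefficients of $B$ lie in $\Phi_p$. Then there is a multiple $q$ of $p$, depending only on $d,p$, and a choice of $\bM^T$ of index $q$, such that
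$$q(K_X+B+\bM_X)\sim qf^*(K_T+B_T+\bM^T_T).$$
\end{thm}

The references put the condition on all coefficients of $B$. This is no restriction, since $\bM^T$ depends only on the generic fiber. After a $\Q$-factorialization, one drops the vertical part of $B$ and passes to a good minimal model over $T$.

\subsection{Boundedness results}
We use the following theorems of Birkar, in dimension at most $d$.

\begin{thm}\label{bir}
(1) \cite[Theorem 1.1]{Bi21} For fixed $\epsilon>0$, the $\epsilon$-lc Fano varieties form a bounded family.

(2) \cite[Theorem 1.10]{Bi19} There is $n=n(d,p)$ as follows. Let $X$ be projective of Fano type and $(X,B,\bM)$ be glc, with $B$ having coefficients in $\Phi_p$, $\bM$ of index $p$, and $-(K_X+B+\bM_X)$ nef. Then there is an $n$-complement $\Theta\geq B$.

(3) \cite[Theorem 1.1]{Bi23b} There is $m=m(d,\epsilon)$ as follows. Let $X$ be projective and $\epsilon$-lc, and let $H$ be nef and big with $H-K_X$ pseudo-effective. Suppose that $H$ is the sum of a pseudo-effective integral divisor and an effective divisor whose nonzero coefficients are at least $1$. Then $|\lfloor mH\rfloor|$ defines a birational map.
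\end{thm}

\begin{lem}\label{section}
Let $Y$ be projective, $\Q$-factorial, $\epsilon$-lc and of Fano type. Let $H$ be nef and big, and let $R$ be a reduced divisor. If $H$ is integral away from $R$ and $H-2R$ is pseudo-effective, then $|\lfloor mH\rfloor|$ defines a birational map, where $m=m(d,\epsilon)$.
\end{lem}
\begin{proof}
Apply Theorem \ref{bir}(3) to $H=(\lfloor H\rfloor-R)+(\{H\}+R)$.
\end{proof}

\begin{lem}\label{acc}
There is $\epsilon_0=\epsilon_0(d,p)\in(0,\frac1{2p})\cap\Q$ such that the following hold whenever $\dim X\leq d$ and the coefficients of $B$ lie in $\Phi_p\cup(1-\epsilon_0,1]$.

(1) If $(X,B,\bM)$ is projective and glc, $\bM$ has index $p$, and $K_X+B+\bM_X\equiv0$, then $B$ has no coefficient in $(1-\epsilon_0,1)$.

(2) If $X$ is $\Q$-factorial and $(X,B)$ is lc, then the pair stays lc when all coefficients greater than $1-\epsilon_0$ are raised to $1$.
\end{lem}
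\begin{proof}
Otherwise take counterexamples with $\epsilon_0\to0$. Their coefficients together form a DCC set. In case (1) this contradicts the global ACC \cite[Theorem 1.6]{BZ16}. In case (2), raising one coefficient at a time gives lc thresholds tending to $1$ from below, against \cite[Theorem 1.1]{HMX14}.
\end{proof}

\section{Proofs of main results}

\subsection{Complements of every large index}
We prove a version of Theorem \ref{main} that is suited to induction.

\begin{defn}
Let $p\in\Z_{>0}$ and $s\in(0,1]\cap\Q$. A \emph{$(p,s)$-datum} consists of a contraction $X\to Z\ni z$, a divisor $O=\sum_D(1-\frac1{m_D})D$ with $m_D\in\Z_{>0}$, a divisor $B=\sum_Db_DD$, and a g-pair $(X,\Omega,\bM)$, subject to the conditions below. Call a prime divisor $D$ \emph{rigid} if $pm_Db_D\in\Z$ and \emph{loose} otherwise, and put
$$\Sigma=\sum_{D\text{ loose}}\frac1{m_D}D.$$
We require that
\begin{itemize}
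\item[(a)] $(X,O)$ is of Fano type over $Z$,
\item[(b)] $(X,\Omega,\bM)$ is glc Calabi--Yau, $\bM$ has index $p$, and $\bM=0$ if $\dim Z>0$, and
\item[(c)] $O\leq B$ and $B+s\Sigma\leq\Omega$.
\end{itemize}
We write $L=-(K_X+B+\bM_X)$. Note that $b_D\in\Phi_p$ when $D$ is rigid.
\end{defn}

\begin{thm}\label{tech}
Given $d,p$, there are $N_0,C\in\Z_{>0}$ such that every $(p,s)$-datum with $\dim X\leq d$ has an $N$-complement $\Theta\geq B$ over $z$, for every $N\geq C/s$ divisible by $N_0$.
\end{thm}

The case $d=0$ is trivial. We assume the theorem in dimension less than $d$, for all $p$. We will enlarge $C$ and replace $N_0$ by a multiple finitely many times, in a way that depends only on $d,p$. In particular $p\mid N$.

By Lemma \ref{extract} we may always assume that $X$ is $\Q$-factorial. Since $L\sim_\Q\Omega-B\geq0$ over $Z$, an MMP on $L$ ends with a model $X'$ on which $L$ is semiample over $Z$. The datum pushes forward to a $(p,s)$-datum on $X'$. By the negativity lemma, the crepant transform of a complement $\Theta'\geq B'$ on $X'$ is a complement $\Theta\geq B$ on $X$. So we may replace $X$ by $X'$ when convenient.

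\begin{lem}\label{lift}
Theorem \ref{tech} holds for data which admit a Calabi--Yau g-pair $(X,\Omega',\bM)$ with $\Omega'\geq B+s\Sigma$ that is not glc, but is glc away from the fiber over $z$.
\end{lem}
\begin{proof}
\emph{Step 1. A plt model.}
Let $\pi:W\to X$ be a log resolution of all the data, including a log Fano boundary $\Delta\geq O$, such that $\bM$ descends to $W$. In this step a subscript $W$ on a boundary denotes its crepant pullback. Put $\Omega^\lambda=(1-\lambda)\Omega+\lambda\Omega'$. Let $\lambda_0\in[0,1)$ be maximal such that $(X,\Omega^{\lambda_0},\bM)$ is glc. Choose $\lambda>\lambda_0$ so close to $\lambda_0$ that each component of $\Omega_W^\lambda$ with coefficient $>1$ has coefficient $1$ in $\Omega_W^{\lambda_0}$. Such components exist, and they map to $z$.

Choose a small $R\geq0$, supported on the simple normal crossing divisor of the resolution, such that $A=-(K_W+\Delta_W+R)$ is ample over $Z$ and $\Delta_W+R$ has coefficients $<1$. Let $t\in(0,1)$ be minimal such that
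$$\Gamma^0=(1-t)\Omega_W^\lambda+t(\Delta_W+R)$$
has coefficients $\leq1$. After perturbing $R$, exactly one component $S$ of $\Gamma^0$ has coefficient $1$. It maps to $z$ and is a glc place of $\Omega^{\lambda_0}$. Moreover
$$-(K_W+\Gamma^0)\sim_\Q(1-t)\bM_W+tA$$
is ample over $Z$.

Replace $\Omega$ by $\Omega^{\lambda_0}$. Extract $S$ if it is exceptional, and give it coefficient $1$ in $B$. Round each $b_D$ up to a multiple of $1/(Nm_D)$. This does not change the rigid coefficients, and for $N\geq2/s$ we get a $(p,s/2)$-datum. Run an MMP on the new $L$ and call the result $Y$. The divisor $S$ is not contracted, since it is not a component of $\Omega-B$. It suffices to find the complement on $Y$, where we keep the notation $O,B,\Omega,L$.

Let $H$ be a small general ample divisor on $Y$. Add to $\Gamma^0$ the strict transform $\widetilde H$ of $H$ and a general member of the ample class $-(K_W+\Gamma^0+\widetilde H)$. The result is a sub-plt Calabi--Yau boundary. Pushing it forward by the birational contraction $W\dashrightarrow Y$ and removing $H$, we get $\Gamma\geq O$ such that
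$$(Y,\Gamma)\text{ is plt},\qquad\lfloor\Gamma\rfloor=S,\qquad-(K_Y+\Gamma)\text{ is ample over }Z.$$

\emph{Step 2. A datum on $S$.}
The variety $S$ is normal and projective. Adjunction gives g-pairs $(S,B_S,\bM^S)$ and $(S,\Omega_S,\bM^S)$, with $\bM^S$ of index $p$, and a klt log Fano pair $(S,\Gamma_S)$. Let $V$ be a prime divisor on $S$. Since $(Y,S)$ is plt, there are integers $l\geq1$ and $k,k_D\geq0$ such that
$$\mult_VB_S=1-\frac1l+\frac1l\Big(\frac kp+\sum_{D\neq S}k_Db_D\Big).$$
The same formula holds for $\Omega$, and it holds for $\Gamma$ without the term $k/p$; see the proof of \cite[Proposition 4.9]{BZ16}.

As $\Gamma\geq O$ and $\mult_V\Gamma_S<1$, at most one $D$ has both $k_D>0$ and $m_D>1$, and then $k_D=1$. Put $m_V=lm_D$ if there is such a $D$, and $m_V=l$ otherwise. Then $O_S=\sum(1-\frac1{m_V})V$ satisfies $O_S\leq\Gamma_S$ and $O_S\leq B_S$, and $lm_D$ divides $m_V$ whenever $k_D>0$. If all $D$ with $k_D>0$ are rigid, then $V$ is rigid. If one of them is loose, then
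$$\mult_V(\Omega_S-B_S)\geq\frac{s}{2lm_D}\geq\frac{s}{2m_V}.$$
So we have a $(p,s/2)$-datum on $S$ over a point. By induction it has an $N$-complement $\Theta_S\geq B_S$.

\emph{Step 3. Lifting.}
Now let $\pi:W\to Y$ be a log resolution to which $\bM$ descends, and let $S'$ be the strict transform of $S$. Let $B_W,\Gamma_W$ and $B_{S'},\Gamma_{S'},\Theta_{S'}$ be the crepant pullbacks. Put
$$G=-N(K_W+\bM_W)-\lfloor NB_W+\Gamma_W\rfloor+S'.$$
Then
$$G-S'=K_W+\{NB_W+\Gamma_W\}+\pi^*(NL-K_Y-\Gamma).$$
By Kawamata--Viehweg vanishing, $H^0(W,G)\to H^0(S',G|_{S'})$ is surjective. The divisor $N\Theta_{S'}$ is integral and at least $NB_{S'}$, and $\Gamma_{S'}$ has coefficients $<1$. Hence $N\Theta_{S'}-\lfloor NB_{S'}+\Gamma_{S'}\rfloor$ is effective. It is linearly equivalent to $G|_{S'}$, so it is the restriction of some $G'\in|G|$. Define
$$N\Theta_W=G'+\lfloor NB_W+\Gamma_W\rfloor-S',\qquad\Theta=\pi_*\Theta_W.$$
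Then $N(K_Y+\Theta+\bM_Y)\sim0$, the coefficient of $S$ in $\Theta$ is $1$, and adjunction to $S$ gives $\Theta_S$. For $D\neq S$ we have $Nb_D\in\frac1{m_D}\Z$ and $\Gamma\geq O$, so
$$N\mult_D\Theta\geq\Big\lfloor Nb_D+1-\frac1{m_D}\Big\rfloor\geq Nb_D.$$
Thus $\Theta\geq B$.

For $0<t<1$, the g-pair $(Y,(1-t)\Theta+t\Gamma,(1-t)\bM)$ is log Fano over $Z$ and restricts to a gklt g-pair on $S$. Apply the connectedness principle first to a log resolution and then to $Y\to Z$ (\cite[Theorem 5.48]{KM98}, \cite[Lemma 2.14]{Bi19}). It shows that $S$ is the only non-gklt place near the fiber over $z$. Letting $t\to0$, we see that $(Y,\Theta,\bM)$ is glc there.
\end{proof}

\begin{lem}\label{fib}
Theorem \ref{tech} holds when $Z$ is a point and $L$ is not big.
\end{lem}
\begin{proof}
We may assume that $L$ is semiample. It defines a contraction $f:X\to T$ with $\dim T<\dim X$. If $T$ is a point, then $\Omega=B$, every divisor is rigid, and Theorem \ref{bir}(2) applies.

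Assume $\dim T>0$. Then $\Omega-B=f^*G$ for an effective $\Q$-Cartier divisor $G$. So all loose divisors are vertical, and Theorem \ref{cbf} gives $q$ and $(T,B_T,\bM^T)$. With $\Omega_T=B_T+G$, the g-pair $(T,\Omega_T,\bM^T)$ is glc Calabi--Yau.

For each prime divisor $P$ on $T$, choose a prime divisor $D$ on $X$ with $f(D)=P$, loose if possible. Put $m_P=e_Dm_D$ and $O_T=\sum(1-\frac1{m_P})P$. By \eqref{disc} we have $B_T\geq O_T$. If $D$ is loose, then $\mult_PG\geq s/m_P$. If $D$ is rigid, compare the coefficients of $D$ in the linear equivalence of Theorem \ref{cbf}. This gives
$$qb_D-qe_D\mult_PB_T\in\Z.$$
Multiplying by $m_D$, we get $qm_P\mult_PB_T\in\Z$.

To see that $(T,O_T)$ is of Fano type, choose a klt boundary $\Delta'\geq O$ with $K_X+\Delta'\sim_\Q-f^*H$ for a small ample divisor $H$ on $T$. Its discriminant is at least $O_T$ by \eqref{disc}, so Lemma \ref{absorb} applies.

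We have obtained a $(q,s)$-datum on $T$. By induction it has an $N$-complement $\Theta_T\geq B_T$, where we may assume $q\mid N$. By Theorem \ref{cbf} and \eqref{disc}, the divisor $B+f^*(\Theta_T-B_T)$ is an $N$-complement on $X$.
\end{proof}

The next lemma is the source of the linear dependence on $1/s$.

\begin{lem}\label{exc}
Theorem \ref{tech} holds when $Z$ is a point, $L$ is big, and every Calabi--Yau g-pair $(X,\Omega',\bM)$ with $\Omega'\geq B$ is gklt.
\end{lem}
\begin{proof}
The hypotheses are preserved by an MMP on $L$, so we may assume that $L$ is nef. Let $\epsilon_0$ be as in Lemma \ref{acc}. Let $\pi:Y\to X$ extract the finitely many exceptional divisors with log discrepancy $<\epsilon_0$ for $(X,B,\bM)$. Then $Y$ is $\Q$-factorial, $\epsilon_0$-lc and of Fano type. Write $L_Y=\pi^*L=-(K_Y+B_Y+\bM_Y)$.

Let $E$ be the sum of the components of $B_Y$ with coefficient $>1-\epsilon_0$. Let $F$ be the sum of the loose divisors not contained in $E$. Every prime divisor $D$ outside $E$ has $m_D\leq1/\epsilon_0$. So the coefficients of $B_Y$ outside $E+F$ lie in $\Phi_p$ and have denominators dividing a multiple $p_1=p_1(d,p)$ of $p$. Also, with $\sigma=s\epsilon_0/2$, condition (c) shows that
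\begin{equation}\label{slack}
L_Y-2\sigma F\quad\text{is pseudo-effective.}
\end{equation}

By Theorem \ref{bir}(1) there is $v=v(d,p)\in\Z_{>0}$ such that every $\epsilon_0$-lc Fano variety of dimension $\leq d$ has a projective embedding in which its anticanonical divisor has degree $\leq v$. Put $c=1/(4v)$. We claim that
\begin{equation}\label{claim}
L_Y-\sigma F-c\sigma E\quad\text{is pseudo-effective.}
\end{equation}

Suppose not. Let $t\in[0,c\sigma)$ be maximal such that $D_t=L_Y-\sigma F-tE$ is pseudo-effective. As $Y$ is a Mori dream space, $t$ is rational and $D_t\sim_\Q R\geq0$. Put
$$\Xi=B_Y+\sigma F+tE+R.$$
Then $(Y,\Xi,\bM)$ is Calabi--Yau, and it is gklt by hypothesis. On the models below, $\Xi$ denotes its crepant transform.

Run an MMP on $D_t-\eta E$ for $\eta>0$. There are only finitely many possible outcomes, so one of them occurs for a sequence $\eta\to0$. We get a birational contraction $Y\dashrightarrow Y_1$ and an extremal contraction of fiber type $Y_1\to T_1$, such that $D_t$ is numerically trivial and $E$ is ample over $T_1$. In particular $R$ is vertical over $T_1$. By \eqref{slack}, the divisor $D_t+tE-\sigma F$ is pseudo-effective. Since $t<c\sigma$, it follows that $cE-F$ is ample over $T_1$.

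Let $Y_2\to Y_1$ be a $\Q$-factorial extraction of all divisors $P$ with $a(P,Y_1,0)<\epsilon_0$. Then $Y_2$ is $\epsilon_0$-lc, and each such $P$ has coefficient in $(1-\epsilon_0,1)$ in $\Xi$. Let $E^*,F^*$ be the pullbacks of $E,F$ from $Y_1$. For an extracted $P$ we have
$$0<a(P,Y_1,\Xi,\bM)<\epsilon_0-(1-\epsilon_0)\mult_PE^*.$$
So $E^*$ has coefficients at most $1$. Its components all have coefficient in $(1-\epsilon_0,1)$ in $\Xi$, and hence $E^*\leq2\Xi$. Moreover $E^*$ is big over $T_1$, and $cE^*-F^*$ is semiample over $T_1$.

Run an MMP on $K_{Y_2}$ over $T_1$. It ends with a Mori fiber space whose general fiber $G$ is an $\epsilon_0$-lc Fano variety. Push our divisors forward and restrict them to $G$. The trace of $\bM$ is pseudo-effective, so $\deg\Xi|_G\leq v$. Therefore
$$\deg F|_G\leq\deg F^*|_G\leq c\deg E^*|_G\leq2cv<1.$$
Since $F|_G$ is effective and integral, it is zero. Also $R|_G=0$, while $E^*|_G\neq0$ by bigness. Thus the coefficients of $\Xi|_G$ lie in $\Phi_p\cup(1-\epsilon_0,1)$, and at least one lies in $(1-\epsilon_0,1)$. This contradicts Lemma \ref{acc}(1) and proves \eqref{claim}.

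Let $m=m(d,\epsilon_0)$ and write $N=mN'$, where we may assume $p_1\mid N'$ and $N'\geq2/(c\sigma)$. By \eqref{claim}, Lemma \ref{section} applies to $N'L_Y$ and $E+F$. So there is $R'\in|\lfloor NL_Y\rfloor|$. Put $\Theta=\frac1N\pi_*(\lceil NB_Y\rceil+R')$. Then $\Theta\geq B$ and $N(K_X+\Theta+\bM_X)\sim0$. By hypothesis $(X,\Theta,\bM)$ is gklt.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
If $\dim Z>0$, add to $\Omega$ the pullbacks of sufficiently many general hyperplane sections through $z$. The resulting $\Omega'$ satisfies the hypothesis of Lemma \ref{lift}.

Assume that $Z$ is a point, and put $B_1=B+\frac s2\Sigma$. Replacing $B$ by $B_1$ gives a $(p,s/2)$-datum. If Lemma \ref{fib} or Lemma \ref{exc} applies to it, we are done. Otherwise there is a Calabi--Yau g-pair $(X,\Omega_1,\bM)$ with $\Omega_1\geq B_1$ which is not gklt. If it is not glc, apply Lemma \ref{lift} to $B$, with $s/2$ in place of $s$.

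So assume that it is glc, and let $S$ be a glc place. Extract $S$ if it is exceptional, give it coefficient $1$ in $B$, and replace $\Omega$ by $\Omega_1$. It suffices to treat this new $(p,s/2)$-datum. If its divisor $L$ is not big, apply Lemma \ref{fib}. If $L$ is big, there is a Calabi--Yau g-pair with boundary $\Omega_2\geq B+\eta S$ for some $\eta>0$. Then $\Omega'=\frac12(\Omega_1+\Omega_2)$ is not glc and $\Omega'\geq B+\frac s4\Sigma$. So Lemma \ref{lift} applies with $s/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N_0,C$ from Theorem \ref{tech}, with $N_0\geq C$, and put $s=C/N$. Consider the lc boundaries $\Omega\geq\frac1p\lfloor p\Delta\rfloor$ which are supported on the support of $\Delta$ and satisfy $K_X+\Omega\sim_\R0/Z$. They form a rational polytope containing $\Delta$. Choose a rational point $\Omega$ of it whose coefficients are within $s$ of those of $\Delta$. Put
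$$b_D=\max\Big\{\mult_D\Omega-s,\ \frac{\lfloor p\mult_D\Delta\rfloor}p\Big\}.$$
With $O=0$ and $\bM=0$ this is a $(p,s)$-datum. Theorem \ref{tech} gives the assertion, with $2C$ in place of $C$.
\end{proof}

\subsection{Thresholds of fibers}
We need the following quantitative form of Birkar's theorem \cite{Bi23a}. The exponent $2^r$ is that of \cite{Ch23} in the toric case. It was obtained in \cite{BDY26} for bounded fibers by Jiao's projection method \cite{Ji26}, and we claim no novelty for the estimate. We include a short proof of the form we need. It also treats one variable at a time, but uses Koll\'ar's torsion-freeness theorem in place of elimination.

\begin{prop}\label{delta}
There is $c_r>0$ as follows. Let $X$ be of Fano type over $Z$, of relative dimension $r$. Let $(X,B)$ be $\epsilon$-lc with $K_X+B\sim_\Q0/Z$, where $0<\epsilon\leq1$. If $E$ and $P$ are prime divisors over $X$ and $Z$ with $\ord_E|_{\CC(Z)}=e\ord_P$, then
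$$a(E,X,B)\geq c_r\epsilon^{2^r}e.$$
\end{prop}

Let $\theta$ be a rational $m$-canonical form of a function field over $\CC$. Put $a_\theta(\ord_E)=1+\frac1m\ord_E\theta$, and extend this homogeneously to rational multiples of $\ord_E$, which we also call divisorial. By the ramification formula, $a_\theta$ is unchanged when a valuation is extended to a finite field extension. For a divisorial valuation $\xi$ of a subfield, let $\mu(\xi)$ be the minimum of $a_\theta$ over the divisorial extensions of $\xi$. In our situation it is an lc threshold over the generic point of $\xi$, so it is attained.

\begin{lem}\label{step}
Let $K$ be a function field over $\CC$, with a divisorial valuation $\zeta$ of value group $\Z$. Let $F$ be a geometrically integral projective variety over $K$, let $y\in K(F)$ be nonconstant, and let $\theta$ be as above on $K(F)$. Suppose that $\mu(\zeta)\geq0$ and that
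$$V=\{g\in K(F)\mid a_\theta(w)+w(g)>0\text{ for all divisorial }w\text{ trivial on }K\}$$
contains $1$ and has dimension at most $J$ over $K$. Then for every $Q\in\Z_{>0}$ there is a divisorial valuation $\xi$ of $K(y)$, with value group $\Z$ and restricting to a positive multiple of $\zeta$, such that
$$\mu(\xi)\leq JQ\,\mu(\zeta)+J(J+1)/Q.$$
\end{lem}
\begin{proof}
Extend $\zeta$ to $\overline K$. For $a\in\overline K$ and $\rho\in\Q$, let $x_{a,\rho}$ be the Gauss valuation in $y-a$ with $x_{a,\rho}(y-a)=\rho$. Every divisorial extension of $\zeta$ to $K(y)$ is the restriction of some $x_{a,\rho}$. Neither $\mu$ nor $\dim V$ changes under a finite extension $K'/K$.

For such an extension, let $\mathcal X$ be a regular projective model of $F_{K'}$ over the valuation ring $\mathcal R$ of $K'$, with special fiber $\mathcal X_0$. We choose it so that $\Div\theta$ and $\mathcal X_0$ together have simple normal crossing support. For $\lambda\in\Q$ put
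$$D_\lambda=-\tfrac1m\Div\theta+\lambda\mathcal X_0,\qquad A_\lambda=\lceil-D_\lambda\rceil\sim_\Q K_{\mathcal X}+\{D_\lambda\}.$$
Then $H^0(\mathcal X,A_\lambda)\otimes K'=V\otimes K'$. By \cite[Corollary 10.15]{Ko95}, the $\mathcal R$-module $H^1(\mathcal X,A_\lambda)$ is torsion-free.

\emph{Step 1. There are $a,\rho$ such that $\mu(x_{a,\rho})=\mu(\zeta)$ and $K(a)/K$ has ramification index at most $J$.}
Take a minimizing valuation $w$, extend it over $\overline K$, and let $x_{a_0,\rho_0}$ be its restriction. Let $K'/K$ be Galois with $a_0\in K'$. Put $\lambda=\mu(\zeta)$. Then $D_\lambda$ has coefficients $\leq1$, and its part $S$ with coefficient $1$ is vertical. By torsion-freeness,
$$H^0(\mathcal X,A_\lambda+S)\to H^0(S,(A_\lambda+S)|_S)$$
is surjective. The source is free of rank $\leq J$. The divisor $A_\lambda+S$ is effective and shares no component with $S$. Hence $S$ has at most $J$ connected components.

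The minimizing quasi-monomial valuations form the dual complex of $S$, and the decomposition group of $K'/K$ permutes its connected components. The stabilizer $H$ of the component containing $w$ has index at most $J$. The image of this component in the tree of valuations of $K'(y)$ is connected and contains $x_{ha_0,\rho_0}$ for all $h\in H$. So it contains $x_{a_0,\rho}$, where
$$\rho=\min\{\rho_0,\ \zeta(ha_0-a_0)\mid h\in H\}.$$
Let $a$ be the average of the $ha_0$. The residue characteristic is zero, so $x_{a,\rho}=x_{a_0,\rho}$. As $a$ is fixed by $H$, it has the required property.

\emph{Step 2. We have $\mu(x_{a,\rho'})\leq\mu(x_{a,\rho})+(J+1)|\rho-\rho'|$.}
After extending $K$ and making an affine change of $y$, we may assume $a=0$ and $\rho'=0$. Let $w$ compute $\mu(x_{0,\rho})$. Choose $\mathcal X$ so that $y$ is a morphism and $w$ is given by a component of $\mathcal X_0$. Fix $\lambda<\mu(x_{0,0})$.

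For general $b\in\CC$, the divisor $G_b=\{y=b\}$ is horizontal and meets only those components of $\mathcal X_0$ which lie over $x_{0,0}$. So $A_\lambda$ is effective near $G_b$, and $1/(y-b)$ defines a section of $\OO_{G_b}(A_\lambda+G_b)$. This section extends on the generic fiber, because $1\in V$. By torsion-freeness it extends on $\mathcal X$. So there is $g_b\in V$ such that $1/(y-b)+g_b$ is a section of $A_\lambda+G_b$. In particular
$$w\Big(\frac1{y-b}+g_b\Big)>\lambda-a_\theta(w).$$

Take distinct general $b_0,\dots,b_J$ and a relation $\sum c_ig_{b_i}=0$ with $\min\zeta(c_i)=0$. Then $h=\sum c_i/(y-b_i)$ satisfies $w(h)>\lambda-a_\theta(w)$. On the other hand, $h\prod(y-b_i)$ is a polynomial over $\mathcal R$ of degree $\leq J$ with nonzero reduction. So $w(h)\leq(J+1)|\rho|$. Now let $\lambda\to\mu(x_{0,0})$.

\emph{Step 3.} Take $a,\rho$ from Step 1. By Dirichlet's theorem there are integers $j$ and $1\leq k\leq Q$ with $|k\rho-j|\leq1/Q$. The restriction of $x_{a,j/k}$ to $K(y)$ equals $\xi/e$, where $\xi$ has value group $\Z$ and $e\leq Jk$. By Step 2,
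$$\mu(\xi)\leq Jk\Big(\mu(\zeta)+\frac{J+1}{kQ}\Big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{delta}]
We use induction on $r$, the case $r=0$ being clear. Extract the divisors with log discrepancy $<1$ for $(X,0)$, and run an MMP on the canonical divisor over $Z$. We may then assume that there is a Mori fiber space $X\to T/Z$ whose generic fiber $F$ is a canonical Fano variety, of dimension $n\leq r$. By Theorem \ref{bir}(1), a bounded multiple of $-K_F$ embeds $F$ over $K=\CC(T)$ with degree at most some $v=v(r)$.

Let $P'$ be a prime divisor over $T$. Choose a rational $m$-canonical form $\theta$ on $X$ with divisor $-mB$ on $F$. After taking a power and multiplying by an element of $K$, we have $a_\theta=a(\cdot,X,B)$ on all valuations over $P'$. Put $\mu_0=\mu(\ord_{P'})>0$, and suppose $\mu_0\leq1$.

Let $s_0,\dots,s_n$ be general linear forms and $y_i=s_i/s_0$. For $k<n$, let $F_k$ be the linear section $\{s_i=y_is_0\mid 1\leq i\leq k\}$ of $F$ over $K(y_1,\dots,y_k)$. It is normal and geometrically integral, with function field $K(F)$. By adjunction, the divisor of $\theta$ on $F_k$ is $m(k\Div s_0-B)|_{F_k}$. Hence the space $V$ of Lemma \ref{step} for $F_k$ embeds in $H^0(F_k,\OO(k))$, whose dimension is bounded in terms of $r$. It contains $1$ since $(F,B|_F)$ is klt.

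Apply Lemma \ref{step} successively to $F_k$ and $y_{k+1}$, with $Q=\lceil\mu_0^{-1/2^{k+1}}\rceil$. We obtain a divisorial valuation $\xi$ of $K(y_1,\dots,y_n)$ over $P'$, with value group $\Z$, such that $\mu(\xi)\leq C_r\mu_0^{1/2^n}$. The field $K(F)$ has degree at most $v$ over $K(y_1,\dots,y_n)$, so $\epsilon\leq v\mu(\xi)$. By \eqref{disc}, all log discrepancies of $(T,B_T,\bM^T)$ are therefore at least $\delta=c\epsilon^{2^n}$, with $c=c(r)>0$.

Now let $P'$ be the divisor over $T$ determined by $E$. The variety $T$ is of Fano type over $Z$, as in the proof of Lemma \ref{fib}. Average $(T,B_T,\bM^T)$ with a log Fano boundary, giving the latter a small weight, and apply Lemma \ref{absorb}. We get a pair $(T,\Delta_T)$ with $K_T+\Delta_T\sim_\Q0/Z$ such that
\begin{equation}\label{base}
(T,\Delta_T)\text{ is }\tfrac\delta2\text{-lc},\qquad a(P',T,\Delta_T)\leq2a(P',T,B_T,\bM^T).
\end{equation}
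The result follows from \eqref{disc} and the induction hypothesis for $T\to Z$, since $2^n\cdot2^{r-n}=2^r$.
\end{proof}

\subsection{Klt complements}
It remains to remove the lc places of a complement. For the horizontal ones we use the following theorem.

\begin{thm}[{\cite[Theorem 1.3]{BDY26}}]\label{bdy}
There is $c'_r>0$ as follows. Let $X$ be a projective $\Q$-Gorenstein variety of Fano type of dimension $r$. Let $B^+\sim_\Q D\sim_\Q-K_X$ be effective, with $(X,B^+)$ $\epsilon$-lc. Then $(X,(1-t)B^++tD)$ is lc for $0\leq t\leq c'_r\epsilon^{2^r-1}$.
\end{thm}

\begin{lem}\label{hor}
Given $r,p$, there are $N_0,C$ as follows. Let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $r$, with $pB$ integral and $L=-(K_X+B)$ nef and big. Let $P$ be a prime divisor over $X$, and let $N\geq C\epsilon^{-2^r}$ be divisible by $N_0$. Then some $G\in|NL|$ satisfies $\ord_PG<N\,a(P,X,B)$.
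\end{lem}
\begin{proof}
We may assume that $X$ is $\Q$-factorial. Choose an $\frac\epsilon2$-lc Calabi--Yau boundary $B^+\geq B$. Take $N_0$, divisible by $p$, from Theorem \ref{main}. That theorem gives an $N_0$-complement $B+G_0$ with $G_0\geq0$. Put $a=a(P,X,B)$. We may assume $\ord_PG_0=a$, since otherwise $G=NG_0$ works. Below, the constants in $O(\cdot)$ depend only on $r,p$.

\emph{Step 1. The system $|N_1L|$ is birational for some $N_1=O(1/\epsilon)$ divisible by $N_0$.}
Let $Y\to X$ extract the divisors $E_j$ with $a_j=a(E_j,X,B)<\epsilon_0(r,p)$, and put $E=\sum E_j$. The pullback of $L$ is
$$L_Y=L^0+\sum a_jE_j,\qquad L^0=-(K_Y+\widetilde B+E),$$
where $\widetilde B$ is the strict transform of $B$. An MMP on $K_Y$ with scaling of $L_Y$ ends with a Mori fiber space, whose general fiber $F$ is an $\epsilon_0$-lc Fano variety. For some $u>0$, the divisor $K_Y+uL_Y$ is pseudo-effective and its pushforward is numerically trivial on $F$.

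The restriction $L^0|_F$ is nef. Otherwise, by Lemma \ref{acc}(2), we could increase the coefficients $1-a_j$ part of the way to $1$ and get an lc Calabi--Yau pair on $F$, against Lemma \ref{acc}(1). As $L_Y|_F$ is ample and $pL^0$ is integral, we get $\deg L_Y|_F\geq\min\{1/p,\epsilon\}$ in any projective embedding. Since $F$ is bounded, $u=O(1/\epsilon)$.

Now $K_Y+uL_Y=(u-1)L_Y-\widetilde B-\sum(1-a_j)E_j$, so $2uL_Y-E$ is pseudo-effective. Apply Lemma \ref{section} to $N'L_Y$ and $E$, where $N'$ is the least multiple of $N_0$ with $N'\geq4u$.

\emph{Step 2.} If some $G_1\in|N_1L|$ has $\ord_PG_1<N_1a$, take $G=G_1+(N-N_1)G_0$. Otherwise we claim that there are $N_2=O(1/\epsilon)$ divisible by $N_0$ and $G_2\in|N_2L|$ with $\ord_PG_2>N_2a$.

This is clear unless all members of $|N_1L|$ have order exactly $N_1a$ along $P$. In that case choose sections $s_0,\dots,s_r$ such that the $y_i=s_i/s_0$ are algebraically independent, and take $K_X=\Div(dy_1\wedge\dots\wedge dy_r)$. The Jacobian divisor $R=K_X+(r+1)\Div s_0$ is effective. The $y_i$ are regular along $P$, so $\ord_P(K_X+B)\geq1-a$. Hence, with $k=(r+1)N_1-1$,
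$$R+B\sim kL,\qquad\ord_P(R+B)\geq ka+1.$$
So $N_2=N_0k$ and $G_2=N_0(R+B)$ prove the claim.

\emph{Step 3.} Apply Theorem \ref{bdy} to $B^+$ and $B+G_2/N_2$. It gives an lc Calabi--Yau boundary $\Delta\geq B+tG_2$ with $1/t=O(\epsilon^{-2^r})$. By \eqref{use}, for $C$ large there is an $N$-complement $\Theta\geq B+\frac1NG_2$. Then
$$G=N(\Theta-B)-G_2+N_2G_0\in|NL|$$
satisfies $\ord_PG<N\ord_P(\Theta-B)\leq Na$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(1) Put $L=-(K_X+B)$, which is semiample over $Z$, and take $N\geq2$ divisible by $p$. It suffices to find, for each prime divisor $E$ over $X$, a member $G\in|NL|$ with
\begin{equation}\label{goal}
\ord_EG<N\,a(E,X,B).
\end{equation}
Indeed, Bertini's theorem on a log resolution of $|NL|$ then shows that $B+\frac1NG$ is a klt $N$-complement for general $G$.

Suppose that $E$ dominates $Z$. Apply Lemma \ref{hor} to the geometric generic fiber, whose ground field is isomorphic to $\CC$. As $Z$ is affine, the global sections of $NL$ span its sections on that fiber. This gives \eqref{goal}.

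Suppose that $E$ does not dominate $Z$, and let $\eta$ be the generic point of its image. Let $g\in\mathfrak m_E$ be general, and let $t$ be rational with $\frac12\min\{\tau,1\}\leq t\leq\min\{\tau,1\}$. Then $(X,B+t\Div f^*g)$ is lc over a neighborhood of $\eta$. Adding a general member of $|L|_\Q$ makes it lc Calabi--Yau there. Apply \eqref{use} at a general closed point of $\overline{\{\eta\}}$. For $C$ large we get an $N$-complement $\Theta\geq B+\frac2N\Div f^*g$ over a neighborhood of $\eta$. Since $\ord_Eg>0$, the divisor
\begin{equation}\label{divide}
G=N(\Theta-B)-\Div f^*g\ \geq\ \Div f^*g
\end{equation}
satisfies \eqref{goal}. Multiplying the corresponding section by a suitable function on $Z$ which does not vanish at $\eta$ makes it a global section.

(2) By (1), it suffices to show $\tau\geq c\epsilon^{2^{r+1}}$ for some $c=c(r)>0$. Choose an $\frac\epsilon2$-lc Calabi--Yau boundary $B^+\geq B$. By Proposition \ref{delta}, the induced g-pair on $Z$ has log discrepancies at least $\delta=c_r(\epsilon/2)^{2^r}$. This settles the divisors $E$ whose image is a curve.

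Let $E$ map to a closed point, and write $\ord_E|_{\CC(Z)}=e\ord_P$. As in \eqref{base}, there is a $\frac\delta2$-lc pair $(Z,\Delta_Z)$ with $e\,a(P,Z,\Delta_Z)\leq2a(E,X,B)$. By \cite[Theorem 1.7]{Ch24}, through each closed point of a $\gamma$-lc surface pair there is a Cartier divisor with lc threshold at least $\gamma^2/24$. Therefore $a(E,X,B)\geq\frac{\delta^2}{192}\ord_E(\mathfrak m_E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{delta} we have $\tau\geq c_r(\epsilon/2)^{2^r}$. Shrink $Z$ so that $z=\Div g$, and repeat the proof of Theorem \ref{thm2}(1) for the subsystem $f^*z+|NL-f^*z|$ of $|NL|$. For divisors over $z$, the required member is given by \eqref{divide}. For the other divisors, multiply the section found there by $g$. So a general member $G$ of this subsystem gives a klt $N$-complement $B+\frac1NG\geq B+\frac1Nf^*z$.
\end{proof}

\begin{thebibliography}{BCHM10}

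\bibitem[A04]{A04} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. 67 (2004), 229--255.

\bibitem[BDY26]{BDY26} P. Bie, P. Du and Z. Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.

\bibitem[Bi19]{Bi19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019), 345--463.

\bibitem[Bi21]{Bi21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021), 347--405.

\bibitem[Bi23a]{Bi23a} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[Bi23b]{Bi23b} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023), 47--105.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon and J. M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

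\bibitem[BZ16]{BZ16} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES 123 (2016), 283--331.

\bibitem[Ch23]{Ch23} B. Chen, \emph{Effective bound for singularities on toric fibrations}, arXiv:2311.00985.

\bibitem[Ch24]{Ch24} B. Chen, \emph{Boundedness of klt complements on Fano fibrations over surfaces}, arXiv:2403.01154.

\bibitem[FM20]{FM20} S. Filipazzi and J. Moraga, \emph{Strong $(\delta,n)$-complements for semi-stable morphisms}, Doc. Math. 25 (2020), 1953--1996.

\bibitem[HMX14]{HMX14} C. D. Hacon, J. M\textsuperscript{c}Kernan and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014), 523--571.

\bibitem[HLS19]{HLS19} J. Han, J. Liu and V. V. Shokurov, \emph{ACC for minimal log discrepancies of exceptional singularities}, arXiv:1904.12642.

\bibitem[Ji26]{Ji26} J. Jiao, \emph{Boundedness of minimal modifications}, arXiv:2610.05638.

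\bibitem[Ko95]{Ko95} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[OA26a]{OA26a} OpenAI, \emph{Bounded klt complements for Fano contractions}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[OA26b]{OA26b} OpenAI, \emph{Uniform Cartier sections for Fano type contractions}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[PS09]{PS09} Yu. G. Prokhorov and V. V. Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. 18 (2009), 151--199.

\bibitem[Sh20]{Sh20} V. V. Shokurov, \emph{Existence and boundedness of $n$-complements}, arXiv:2012.06495.

\end{thebibliography}

\end{document}
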